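\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H^2}
\newcommand{\bH}{\mathbf H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bP}{\mathbb P}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
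\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Multiplicity one for Navier--Stokes/Mean Curvature Flow]{Multiplicity one and a structure theorem for the three-dimensional Navier--Stokes/Mean Curvature Flow system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two incompressible fluids in $\R^3$, of equal density and viscosity, separated by an interface which carries surface tension and moves by mean curvature relative to the flow. The known global solutions are varifolds, which may carry hidden area and need not be regular at any time. For every bounded Lipschitz initial domain and every initial velocity of finite energy we construct a global solution with the following properties. As long as the velocity stays bounded in $L^6$, the interface has multiplicity one, whatever singularities it goes through, and on an open set of times of full measure the solution is strong, with an embedded $C^3$ interface. With no assumption on the velocity, the solution is strong outside a closed set of times whose measure is smaller than any prescribed number. The main tool is a two-point monotonicity formula. It shows that a subcritical divergence-free drift cannot make the sheets of a mean curvature flow of bounded genus collapse onto each other.
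\end{abstract}

\maketitle

\section{Introduction}

The films of a dry foam are permeable. Gas leaks through them at a rate proportional to the pressure jump, hence to the mean curvature, while the films are carried by the gas and pull on it by surface tension (cf.\ \cite{SS}). We study the two-phase version of this model in $\R^3$. As in a foam, the two phases have the same density and viscosity, and we set all physical constants equal to one. Let $E_t$ be the bounded phase and $\Gamma_t=\partial E_t$. Denote by $n$ the inner normal, by $H$ the mean curvature and by $V$ the normal speed of $\Gamma_t$. With $v$ the velocity and $\pi$ the pressure, the Navier--Stokes/Mean Curvature Flow system is
\begin{align}
V&=H+v\cdot n&&\text{on }\Gamma_t,\label{mcf}\\
\partial_tv+\Div(v\otimes v)-\Delta v+\nabla\pi&=Hn\,\cH\llcorner\Gamma_t,\qquad \Div v=0&&\text{in }\R^3.\label{ns}
\end{align}
Smooth solutions satisfy
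\begin{equation}\label{enid}
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\int_{\R^3}|v|^2+\cH(\Gamma_t)\Big)=-\int_{\R^3}|\nabla v|^2-\int_{\Gamma_t}H^2 .
\end{equation}

Strong solutions exist for a short time \cite{AM,HL}, but necks pinch and bubbles vanish, so a global theory has to be a weak one. Liu, Sato and Tonegawa \cite{LST} built global varifold solutions for shear thickening fluids. For Newtonian fluids the first global result is due to Poiatti \cite{P}, who constructed De Giorgi varifold solutions on the torus in dimensions two and three and proved their weak-strong uniqueness. These varifolds are rectifiable, and their integrality is left open there. Liu and Tonegawa \cite{LT2} then obtained integral Brakke solutions in dimension two. In dimension three the energy class of $v$ is supercritical for \eqref{mcf}, cf.\ \cite{LT1}.

In all these global results the surface that pulls on the fluid may be larger than the phase boundary. Two sheets of an approximate solution can collapse in the limit. They then leave a hidden double layer, which separates nothing and still exerts a force in \eqref{ns}. Distributional ($BV$) solutions are usually obtained by \emph{assuming} that this does not happen, as in the energy convergence hypothesis of \cite{LuS,LaS}; see the discussion in \cite{P}. The same phenomenon blocks the regularity theory \cite{Br,KT}, which needs multiplicity one. One would like to know whether \eqref{mcf}--\eqref{ns} can be solved through singularities by an actual interface, and whether the solution is classical most of the time, as Leray \cite{Ler} proved for a single fluid. Our main result addresses both questions (cf.\ Theorem \ref{thm:ns}).

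\begin{theorem*}[Structure theorem]
Let $E_0\subset\R^3$ be a bounded Lipschitz domain, let $v_0\in L^2$ be divergence-free and let $\delta>0$. There is a global integral varifold solution with the following properties.
\begin{itemize}
\item Up to the first time at which $\|v(t)\|_{L^6}$ blows up, if there is one, it is a $BV$ solution, and it is a strong solution on an open set of times of full measure.
\item In any case it is a strong solution, with an embedded interface of multiplicity one, outside a closed set of times of measure less than $\delta$.
\end{itemize}
\end{theorem*}

Singularities of the interface alone thus never create multiplicity. For smooth $E_0$ the blow-up time of $v$ is bounded below without reference to the curvature of $\partial E_0$. Small drops of any shape disappear before that time, and for them we obtain global $BV$ solutions which are strong at almost every time (Remark \ref{rem:small}).

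The core of the proof is a statement on \eqref{mcf} alone (cf.\ Theorem \ref{thm:drift}).

\begin{theorem*}[Multiplicity one under a rough drift]
Consider a Brakke flow whose time slices are limits of embedded surfaces of bounded genus, driven by a divergence-free field $u\in L^2_tH^1_x\cap L^\infty_tL^6_x$. If it has multiplicity one initially, then it has multiplicity one and is a closed embedded $C^1$ surface at almost every later time.
\end{theorem*}

For the flow without drift, Bamler and Kleiner \cite{BK} proved Ilmanen's multiplicity one conjecture \cite{Ilm} by means of a pointwise differential inequality for the distance between sheets. The recent preprint \cite{first} gives another proof at the first singular time, through a monotone quantity in the tradition of \cite{Hui98,And}. These results concern all tangent flows, and for $u=0$ they are finer than ours. In our setting the velocity is not known to be bounded near a singularity of the interface, and the gap between two sheets can be far smaller than the displacement caused by the drift. The drift therefore cannot be treated as an error term. We use instead the integral quantity
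\begin{equation}\label{Fintro}
\cF_s=\int_{\Gamma_t}\int_{\Gamma_t}\big(1-n(x)\cdot n(y)\big)\,s^{-2}K\Big(\frac{x-y}s\Big),\qquad K(z)=\frac{\exp(-\sqrt{|z|})}{4\pi|z|},
\end{equation}
which is reminiscent of the nonlocal functionals of \cite{BBM}. Adjacent sheets have opposite normals, so as $s\to0$ it measures the hidden area. After integration by parts on $\Gamma_t\times\Gamma_t$, the leading term of its time derivative is
\[
-\iint\big(1-n(x)\cdot n(y)\big)\,|n(x)\times n(y)|^2\,s^{-4}\Delta K\Big(\frac{x-y}s\Big).
\]
The kernel is strictly subharmonic away from the origin, and its Dirac mass does not contribute because embedded sheets do not cross. The remaining curvature terms are controlled by the Gauss--Bonnet formula, as in \cite{Ilm}. The drift is controlled by incompressibility: its normal component is a tangential derivative of a vector potential, a fact whose planar version is used in \cite{LT2} for another purpose. The same dissipation term also excludes touching points at almost every time.

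To obtain approximate solutions of bounded genus we alternate transport with the flows of \cite{BK}. Leray's argument then provides time intervals on which $v$ is bounded in $L^6$, and a surgery removes the hidden layers that may have been created in between.

We do not know whether one can take $\delta=0$ in general. Remark \ref{rem:sharp} shows that a drift with the scaling of a Navier--Stokes singularity can create multiplicity, so this cannot be decided from \eqref{mcf} alone. Unlike the existence result of \cite{P}, ours does not cover unequal viscosities or arbitrary initial sets of finite perimeter.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes the notation and states the results that we borrow. The main theorems are in Section \ref{sec:main}. Theorem \ref{thm:drift} is proved in Section \ref{sec:drift} and Theorem \ref{thm:ns} in Section \ref{sec:ns}.

\section{Preliminaries}\label{sec:prelim}

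We write $\|\cdot\|_q$ for the norm of $L^q(\R^3)$, $L^2_\sigma$ for the divergence-free fields in $L^2$, and $\bP$ for the Leray projector. H\"older classes in space-time are parabolic. A \emph{smooth set} is a bounded open set $E\subset\R^3$, possibly empty, with $C^\infty$ boundary $\Gamma$. Its \emph{genus} is the sum of the genera of the components of $\Gamma$. We put $A=-\nabla_\Gamma n$, $H=\tr A$ and $\bH=Hn$, and note that $\nabla\chi_E=n\,\cH\llcorner\Gamma$. If the genus is at most $g$, the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\int_\Gamma|A|^2\le\int_\Gamma H^2+8\pi g .
\end{equation}

\subsection{Measures and varifolds}
For a Radon measure $\omega$ on $\R^3$ let
\[
\Theta(\omega):=\sup_{x\in\R^3,\ \tau>0}\int\rho_{x,\tau}\d\omega,\qquad \rho_{x,\tau}(y):=\frac1{4\pi\tau}\exp\Big(-\frac{|x-y|^2}{4\tau}\Big).
\]
This is comparable to $\sup_{x,r}r^{-2}\omega(B_r(x))$. By the Meyers--Ziemer inequality $\int|f|\d\omega\le C\Theta(\omega)\|\nabla f\|_1$ \cite{MZ}, every $u\in H^1(\R^3)$ has a trace when $\Theta(\omega)<\infty$, and
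\begin{equation}\label{trace}
\int|u|^2\d\omega\le C\Theta(\omega)\|u\|_2\|\nabla u\|_2,\qquad \int|u|^4\d\omega\le C\Theta(\omega)\|u\|_6^3\|\nabla u\|_2 .
\end{equation}

We identify an integral $2$-varifold with its weight $\omega$. Suppose that it has finite mass and a generalized mean curvature $\bH\in L^2(\omega)$; this always means that the first variation has no singular part. Simon's monotonicity formula (\cite{Sim}, \cite[Appendix A]{KS}) gives, for $r<R$ and $0<\eta\le1$,
\begin{equation}\label{simon}
r^{-2}\omega(B_r(x))\le(1+\eta)R^{-2}\omega(B_R(x))+\frac C\eta\int_{B_R(x)}|\bH|^2\d\omega .
\end{equation}
The density $\theta(x)$ exists everywhere and is at least $1$ on $\Sigma:=\spt\omega$, and $\omega=\theta\,\cH\llcorner\Sigma$. Moreover
\begin{equation}\label{willmore}
\Theta(\omega)\le C\int|\bH|^2\d\omega,\qquad\text{and}\qquad \int|\bH|^2\d\omega\ge16\pi\quad\text{if }\omega\ne0 .
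\end{equation}
A smooth closed connected surface has diameter at most $C(\cH(\Gamma)\int_\Gamma H^2)^{1/2}$ \cite[Lemma 1.1]{Sim}.

An \emph{oriented integral varifold} is a measure on $\R^3\times\mathbb S^2$ of the form
\[
\mu=\cH\llcorner\Sigma\otimes\big(\theta(x,n)\delta_n+\theta(x,-n)\delta_{-n}\big),
\]
where $\Sigma$ is rectifiable with normals $\pm n$ and $\theta(x,\pm n)$ are nonnegative integers. Those that satisfy $\int p\d\mu(\cdot,p)=\nabla\chi$ for some function $\chi$ are compact under local bounds on mass and first variation \cite[Theorem 3.1]{Hut}.

\subsection{Three results from the literature}

\emph{(R1) Mean curvature flow through singularities.} The outermost flow of a closed embedded surface in $\R^3$ is the support of a Brakke flow of multiplicity one, and its singular set is closed and has parabolic dimension at most one \cite[Section 1.2]{BK}. At almost every time it is a smooth closed embedded surface, of genus not larger than the initial one (\cite{Wh}, \cite[Theorem A.1]{HMW}).

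The complement of the singular set in space-time is simply connected, so the regular part bounds a bounded region. The Gauss--Green formula holds for this region because the singular set is $\mathcal H^3$-null. Its indicator therefore solves $\partial_t\chi+\bH\cdot\nabla\chi=0$ in distributions.

\smallskip
\emph{(R2) Local regularity} (\cite{KT,Ton}, \cite[Theorems 2.2 and 2.3]{ST}). Let $\omega_t$ have bounded $\Theta$ and multiplicity one for a.e.\ $t$, and satisfy Brakke's inequality \eqref{brakke} below with $\int(\int|u|^4\d\omega_t)^2\d t<\infty$. Rescale parabolically about $(x_j,t_j)$ by $1/s_j\to\infty$. Suppose that, for all rescaled times in $[0,2]$, the measures converge to a fixed plane of multiplicity one through the origin, and that the supports converge to it locally uniformly. Then for large $j$ the set $\spt\omega_t\cap B_{s_j/4}(x_j)$, $|t-t_j-s_j^2|<s_j^2/8$, is a $C^{1,1/4}$ graph. If $u\in C^{0,\alpha}$ with $0<\alpha<1$, the graph is $C^{2,\alpha}$ and $V=H+u\cdot n$ holds pointwise.

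\smallskip
\emph{(R3) Graphical decomposition} (\cite[Lemma 2.1]{Sim}, see also \cite{Ilm}). Given $\Lambda,\gamma>0$ there is $\eps>0$ with the following property. Let $\Gamma$ be a smooth closed embedded surface with $\Theta(\cH\llcorner\Gamma)\le\Lambda$ and $\int_{\Gamma\cap B_R}|A|^2\le\eps$. Then $\Gamma$ contains finitely many discs, called pimples, of total diameter at most $\gamma R$, such that the following holds whenever $r\in(R/4,R/2)$ and $\partial B_r$ is transversal to $\Gamma$ and misses the pimples. The set $\Gamma\cap\overline B_r$ is a disjoint union of at most $C\Lambda$ topological discs. Apart from pimples, each of them is a graph with gradient at most $\gamma$ over a subset of a plane.

\section{Main results}\label{sec:main}

\subsection{Mean Curvature Flow with a divergence-free drift}

\begin{definition}[Admissible couples]\label{def:adm}
Let $\chi=\chi_E\in BV(\R^3;\{0,1\})$ and let $\omega$ be a finite measure. We set
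\[
\cW_g(\chi,\omega):=\inf\ \liminf_{j\to\infty}\int_{\partial E_j}H^2 ,
\]
where the infimum runs over all sequences of smooth sets $E_j$ of genus at most $g$, contained in a fixed ball, with $\chi_{E_j}\to\chi$ in $L^1$ and $|\nabla\chi_{E_j}|\rightharpoonup\omega$. The couple is \emph{admissible} if $\cW_g(\chi,\omega)<\infty$ for some $g$.
\end{definition}

In this case $\omega\ge|\nabla\chi|$ is an integral varifold with $\int|\bH|^2\d\omega\le\cW_g$, see Lemma \ref{lem:struct}.

\begin{definition}[Flows with drift]\label{def:flow}
Let $u\in L^2(a,b;H^1(\R^3))$ be divergence-free. A family $(\chi_t,\omega_t)_{t\in[a,b]}$, with $\chi_t\in BV(\R^3;\{0,1\})$ and $|\nabla\chi_t|\le\omega_t$, is a \emph{flow with drift $u$} if:
\begin{enumerate}
\item \emph{(Bounds).} $\sup_t(\omega_t(\R^3)+\Theta(\omega_t))<\infty$, and $\int_a^b\cW_g(\chi_t,\omega_t)\d t<\infty$ for some $g$.
\item \emph{(Transport).} $\chi\in C([a,b];L^1_{\rm loc})$ and, in distributions,
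\begin{equation}\label{transport}
\partial_t\chi+\Div(\chi u)+\bH\cdot\nabla\chi=0 .
\end{equation}
\item \emph{(Brakke's inequality).} For all $t_1<t_2$ and $0\le\phi\in C^1_c(\R^3\times[a,b])$,
\begin{equation}\label{brakke}
\int\phi\d\omega_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+(\nabla\phi-\phi\bH)\cdot(\bH+u^\perp)\big)\d\omega_t\d t,
\end{equation}
where $u^\perp$ is the normal part of $u$.
\end{enumerate}
\end{definition}

\begin{theorem}[Multiplicity one under a rough drift]\label{thm:drift}
Let $(\chi_t,\omega_t)_{t\in[a,b]}$ be a flow with drift $u$. Suppose that $\|u\|_{L^\infty L^6}$, $\|\nabla u\|_{L^2L^2}$, $\Theta(\omega_a)$ and $b-a$ are at most $\Lambda<\infty$. There is a constant $C(\Lambda)$ such that, with
\[
a':=a+C(\Lambda)\,(\omega_a-|\nabla\chi_a|)(\R^3),
\]
the following holds.
\begin{itemize}
\item[(i)] For a.e.\ $t\in(a,b)$ and every integer $l\ge1$, the varifold $\cH\llcorner\{\theta_t=l\}$ has generalized mean curvature $\bH$. In particular it has no boundary.
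\item[(ii)] $\omega_t=|\nabla\chi_t|$ for a.e.\ $t\in(a',b)$.
\item[(iii)] On an open subset of $(a',b)$ of full measure, $\omega_t=|\nabla\chi_t|=\cH\llcorner\Gamma_t$ for a $C^{1,1/4}$ family of closed embedded surfaces $\Gamma_t$, possibly empty.
\end{itemize}
\end{theorem}

\begin{remark}[A critical drift can create multiplicity]\label{rem:sharp}
Drill a very long thin tunnel into a ball. This gives a smooth set $G$ with connected boundary $\Gamma$ and $\int_\Gamma H<0$. After a dilation, $\int_\Gamma H=-\frac32|G|$. Then $\frac12x\cdot n-H$ has mean zero on $\Gamma$, so it equals $U\cdot n$ for some divergence-free $U\in C_c^\infty$. The surfaces $\sqrt t\,\Gamma$ move by $V=H+u\cdot n$, where
\[
u=t^{-1/2}U(x/\sqrt t)\in L^\infty(0,1;L^2\cap L^3)\cap L^2(0,1;H^1).
\]
Hence $\chi_t=0$, $\omega_t=2\cH\llcorner\sqrt t\,\Gamma$ is a flow with drift $u$ starting from $\omega_0=0$. Conclusion (ii) thus fails for drifts in the energy class, and even in $L^\infty L^3$.
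\end{remark}

\subsection{The coupled system}

\begin{definition}[Solutions and regular times]\label{def:sol}
Let $\cE_0:=\frac12\|v_0\|_2^2+|\nabla\chi_0|(\R^3)$. A triple $(\chi,\omega,v)$ is an \emph{integral varifold solution} with data $(\chi_0,v_0)$ if:
\begin{enumerate}
\item $(\chi_t,\omega_t)$ is admissible for a.e.\ $t>0$. The maps $\chi\in C([0,\infty);L^1_{\rm loc})$ and $v\in C_w([0,\infty);L^2_\sigma)$ take the initial values $\chi_0$ and $v_0$.
\item Equation \eqref{transport} holds with $u=v$, and $\partial_tv+\Div(v\otimes v)-\Delta v=\bH\omega_t$ holds when tested with divergence-free fields in $C_c^\infty$.
\item For a.e.\ $t>0$,
\begin{equation}\label{energy}
\frac12\|v(t)\|_2^2+\omega_t(\R^3)+\int_0^t\Big(\|\nabla v\|_2^2+\int|\bH|^2\d\omega_{t'}\Big)\d t'\le\cE_0 .
\end{equation}
\end{enumerate}
It is a \emph{$BV$ solution} on an interval if $\omega_t=|\nabla\chi_t|$ for a.e.\ $t$ in that interval.

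A positive time is \emph{regular} if the solution is strong in a neighborhood $I$ of it, in the following sense. We have $\omega_t=|\nabla\chi_t|=\cH\llcorner\Gamma_t$, where the closed embedded surfaces $\Gamma_t$ form a $C^{3,\alpha}$ family for all $\alpha<1$ and satisfy \eqref{mcf} pointwise. Moreover $\partial_tv,\nabla^2v\in L^q(\R^3\times I)$ for all $2\le q<\infty$, and \eqref{ns} holds with a pressure whose gradient is in $L^q$ in each phase and which jumps by $H$ across $\Gamma_t$.
\end{definition}

\begin{theorem}[Structure theorem]\label{thm:ns}
Let $\chi_0$ be the indicator of a bounded Lipschitz domain, let $v_0\in L^2_\sigma$ and let $\delta>0$. There is an integral varifold solution on $(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] The times in $(0,\infty)$ which are not regular form a relatively closed set of measure less than $\delta$.
\item[(ii)] Let $T^*:=\sup\{T\ge0:v\in L^\infty(0,T;L^6)\}$, which is positive if $v_0\in L^6$. On $(0,T^*)$ the solution is a $BV$ solution and almost every time is regular.
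\item[(iii)] For a.e.\ $t>0$ each level set of the multiplicity is a varifold without boundary, as in Theorem \ref{thm:drift}(i).
\end{itemize}
\end{theorem}

\begin{remark}[De Giorgi solutions]
The density of $\bH\cdot\nabla\chi$ with respect to $\omega_t$ is at most $|\bH|$ in modulus. So \eqref{transport} and \eqref{energy} imply the whole-space version of the dissipation inequality of \cite{P} from the initial time.
\end{remark}

\begin{remark}[Small drops]\label{rem:small}
Fix $v_0\in L^2_\sigma\cap L^6$ and a bounded Lipschitz domain $E_0$, and start from $rE_0$ with $r\le1$. Since $\Theta$ is scale invariant, Proposition \ref{prop:limit} bounds $\|v\|_6$ on an interval $[0,\tau]$, uniformly in $r$. Take $\phi=1$ in \eqref{brakke} and argue as in \eqref{ode} below, with $\omega_t$ in place of $\varrho_t$. This shows that the interface disappears by the time $Cr^2$. If $Cr^2<\tau$, we continue with a Leray solution and the empty interface. The result is a global $BV$ solution for which almost every time is regular.
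\end{remark}

\section{Proof of Theorem \ref{thm:drift}}\label{sec:drift}

For two points $(x,p)$ and $(y,q)$ of $\R^3\times\mathbb S^2$ we always write
\[
z:=x-y,\qquad c:=p\cdot q,\qquad e:=q-cp,\qquad e':=p-cq,\qquad \sigma:=|e|=|e'|=\sqrt{1-c^2}.
\]
The symbol $\iint$ without a measure stands for integration against $\mathrm d\mu(x,p)\d\mu(y,q)$. The quantities $A,H$ are evaluated at $(x,p)$, and $A',H'$ at $(y,q)$.

\subsection{Some preliminary lemmas}

\begin{lemma}\label{lem:struct}
Let $\cW:=\cW_g(\chi,\omega)<\infty$. There is a unique oriented integral varifold $\mu$ with weight $\omega$ and $\int p\d\mu(\cdot,p)=\nabla\chi$. There is a unique field of symmetric matrices $A\in L^2(\mu)$ with $Ap=0$ such that, with $H:=\tr A$,
\begin{equation}\label{ibp}
\int\D\phi\d\mu=-\int\phi Hp\d\mu,\qquad \D\phi:=(I-p\otimes p)\nabla_x\phi-A\nabla_p\phi,
\end{equation}
for all $\phi\in C^1(\R^3\times\R^3)$. We have $Hp=\bH(x)$, $\int H^2\d\mu\le\cW$ and $\int|A|^2\d\mu\le\cW+8\pi g$. Finally, for $\mu$-a.e.\ $(x,p)$ and all $R,\eta>0$,
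\begin{equation}\label{apdiff}
\lim_{s\to0}s^{-2}\mu\{(y,q):|z|<Rs,\ |e-cAz|>\eta s\}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $E_j$ as in Definition \ref{def:adm} with $\int_{\partial E_j}H^2$ bounded. A subsequence of the associated oriented varifolds converges to an oriented integral varifold $\mu$. The measures $\omega$ and $\nabla\chi$ determine the sum and the difference of $\theta(x,\pm p)$, so $\mu$ is unique. On $\partial E_j$, \eqref{ibp} is the divergence theorem for $\phi(x,n(x))$. By \eqref{GB} the second fundamental forms converge weakly along a subsequence, in the sense of \cite[Theorem 4.4.2]{Hut}. This gives $A$, \eqref{ibp} and the bounds.

Mantegazza \cite[Section 5]{Man} proved that the tangent projection of an integral curvature varifold with boundary is approximately differentiable almost everywhere, and that its derivative is the generalized curvature. To apply this to each orientation separately, fix $\xi\in\mathbb S^2$. Insert in \eqref{ibp} the functions $\phi(x,I-p\otimes p)f_j(p\cdot\xi)$, where the $f_j$ are mollifications of $\one_{(\beta,\infty)}$. For a.e.\ $\beta\in(0,1)$ the integrals $\int f_j'(p\cdot\xi)|A|\d\mu$ stay bounded, so the extra term tends to a measure. Thus $\mu\llcorner\{p\cdot\xi>\beta\}$ is a curvature varifold with boundary, and it carries only one orientation at each point. Hence
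\[
q\otimes q=p\otimes p+Az\otimes p+p\otimes Az+o(|z|)
\]
in the approximate sense at almost each of its points. Countably many such sets cover $\mathbb S^2$, and \eqref{apdiff} follows at their density points. It determines $A$ and shows that $A(x,-p)=-A(x,p)$. In particular $Hp$ depends on $x$ only, and it equals $\bH$ by \eqref{ibp}.
\end{proof}

By \eqref{ibp}, $\int\D\cdot Z\d\mu=0$ for every field $Z(x,p)$ orthogonal to $p$. Let $\D'$ be the operator $\D$ in the variables $(y,q)$. We have
\begin{equation}\label{rules}
\D p=-A,\qquad \D c=-Ae,\qquad \D\cdot e=cH,\qquad \D'c=-A'e',\qquad \D'\cdot e'=cH' .
\end{equation}
The next identity expresses the full divergence of a field through derivatives tangential to the two sheets.

\begin{lemma}\label{lem:twopoint}
Let $(\chi,\omega)$ be admissible, let $w=w(c)$ be a polynomial with derivative $\dot w$, and let $X=X(z)$ be a smooth odd vector field. Then
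\begin{equation}\label{twopoint}
\iint w\sigma^2\Div X=\iint\big(-wc\,(2cHp+He+Ae)+Y_0\big)\cdot X,
\end{equation}
where $Y_0$ does not depend on $X$ and $|Y_0|\le C(|w|+|\dot w|)\sigma^2|A|$.
\end{lemma}

\begin{proof}
Since $\sigma^2p=ce+e'$, we have
\[
\sigma^2\Div X=\sigma^2\,\D\cdot X+c\,p\cdot(e\cdot\D)X-p\cdot(e'\cdot\D')X .
\]
Multiply by $w$ and integrate each term by parts, using \eqref{ibp} and \eqref{rules}:
\begin{align*}
\iint w\sigma^2\,\D\cdot X&=\iint\big((\dot w\sigma^2-2wc)Ae-w\sigma^2Hp\big)\cdot X,\\
\iint wc\,p\cdot(e\cdot\D)X&=\iint\big(wc\,Ae-wc^2Hp+(\dot wc+w)(Ae\cdot e)p\big)\cdot X,\\
-\iint w\,p\cdot(e'\cdot\D')X&=\iint(wcH'-\dot wA'e'\cdot e')\,p\cdot X=-\iint(wcH-\dot wAe\cdot e)\,q\cdot X .
\end{align*}
In the last step we exchanged the two points and used that $X$ is odd. Add the three lines and write $q=cp+e$.
\end{proof}

Let $K$ be the kernel in \eqref{Fintro}. With $r=|z|>0$,
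\[
\Delta K=\frac{\exp(-\sqrt r)}{16\pi}\big(r^{-2}+r^{-5/2}\big)>0 .
\]
From now on $\Delta K$ denotes this function. If $P$ is a plane through the origin and $B:P\to P$ is linear, polar coordinates give
\begin{equation}\label{moments}
\int_PK=1,\qquad \int_PBz\cdot\nabla K=-\tr B,\qquad \int_P|Bz|^2\Delta K=|B|^2 .
\end{equation}
Set $\widetilde K:=r^{-3/2}\exp(-\sqrt r/2)$, $K_s:=s^{-2}K(\cdot/s)$, $\widetilde K_s:=s^{-2}\widetilde K(\cdot/s)$ and $N_s:=|\nabla K_s|+|z||\nabla^2K_s|$. Since $N_1\le Cr^{-2}(1+r)\exp(-\sqrt r)$, we have
\begin{equation}\label{kernel}
K_s+|z|N_s+\frac{N_s^2}{\Delta K_s}\le C\widetilde K_s,\qquad \Delta K_s\ge C^{-1}s^{-4}\ \text{ on }B_s,\qquad \widetilde K_s*\omega\le C\Theta(\omega).
\end{equation}
The part of the last convolution where $|z|\notin(s/R,Rs)$ is at most $C\Theta(\omega)R^{-1/2}$.

Fix a smooth $\zeta:\R\to[0,1]$ which vanishes below $1$ and equals $1$ above $2$. For $\eps<s$ let $K_{s,\eps}:=\zeta(|z|/\eps)K_s$. Then
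\begin{equation}\label{cutoff}
|\nabla K_{s,\eps}|+|z||\nabla^2K_{s,\eps}|\le CN_s\one_{|z|>\eps},\qquad |\Delta K_{s,\eps}-\one_{|z|>\eps}\Delta K_s|\le\frac C{s\eps^3}\one_{|z|<2\eps}.
\end{equation}

The following lemma records the fact that sheets do not cross. It is a two-surface analogue of the inequality $\int|\nabla f|^4/f^2\le C\int|\nabla^2f|^2$ for $f\ge0$, cf.\ \cite{LV}.

\begin{lemma}\label{lem:nocross}
If $\cW:=\cW_g(\chi,\omega)<\infty$, then
\begin{equation}\label{nocross}
\iint_{|z|<s}\sigma^4\le C(\cW+g)^2s^4\quad\text{for all }s>0,\qquad\text{and}\qquad \lim_{\eps\to0}\eps^{-3}\iint_{|z|<\eps}\sigma^2=0 .
\end{equation}
The quantity under the limit is at most $C(\cW+g)(\Theta(\omega)\,\omega(\R^3))^{1/2}$.
\end{lemma}

\begin{proof}
Consider first a smooth set, and use \eqref{twopoint} with $w=\sigma^2$ and $X=\nabla K_{s,\eps}$. Its boundary $\Gamma$ is embedded, so $\sigma\le C_\Gamma|z|$, and we may let $\eps\to0$ by \eqref{cutoff}. With \eqref{kernel} we obtain
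\[
\iint\sigma^4\Delta K_s\le C\iint\sigma^2|A|N_s\le\frac12\iint\sigma^4\Delta K_s+C\,\Theta(\cH\llcorner\Gamma)\int_\Gamma|A|^2 .
\]
By \eqref{GB} and \eqref{willmore} this proves the first claim for smooth sets. It passes to the limit along approximating sequences.

The last claim follows from the Cauchy--Schwarz inequality. For the limit, note that the region $\sigma\le\eps^{3/4}$ contributes $O(\eps^{1/2})$. The rest of $\{|z|<\eps\}$ has measure $o(\eps^2)$ by \eqref{apdiff} and dominated convergence. By Cauchy--Schwarz it contributes $o(1)$.
\end{proof}

\begin{lemma}\label{lem:blowup}
Let $(\chi,\omega)$ be admissible, $x_j\in\Sigma=\spt\omega$ and $s_j\to0$. Along a subsequence, the dilations of $\mu$ about $x_j$ by $1/s_j$ converge to a finite sum of parallel oriented planes, one of which contains the origin. The supports converge locally in Hausdorff distance. If the planes that meet $B_1$ have total multiplicity at least two, both orientations occur among them.

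If moreover $\cH\llcorner\Sigma$ has generalized mean curvature in $L^2$ and has density one at $\lim x_j$, then the limit is supported on one plane.
\end{lemma}

\begin{proof}
We have $\int_{B_{Rs_j}(x_j)}|A|^2\d\mu\to0$ for every $R$. So the limit is an oriented integral varifold with $\Theta<\infty$ which satisfies \eqref{ibp} with $A=0$ for compactly supported $\phi$. The supports converge by \eqref{simon}. Testing with products $\phi_1(x)\phi_2(p)$ and disintegrating with respect to $p$, we find that the part with normal $p$ is invariant under translations orthogonal to $p$. The limit is thus a superposition of planes. By integrality and the bound on $\Theta$ it is a finite sum. The first estimate in \eqref{nocross} is scale invariant and fails for two crossing planes, so the planes are parallel. Their signed sum is the gradient of an indicator function, which gives the claim on orientations.

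Under the additional assumption, \eqref{simon} gives $\limsup_j(Rs_j)^{-2}\cH(\Sigma\cap B_{Rs_j}(x_j))\le\pi$ for every $R$. It also shows that the limit of the dilations of $\cH\llcorner\Sigma$ has density at least one on each plane. Hence there is only one plane.
\end{proof}

We shall also need Huisken's formula \cite{Hui90} with a drift, used as in \cite{TT}. Since $\omega_t$ is finite and $\bH,u\in L^2(\mathrm d\omega_t\d t)$, a cutoff argument allows in \eqref{transport} and \eqref{brakke} any $C^1$ test function which is bounded together with its derivatives.

\begin{lemma}\label{lem:huisken}
Consider a flow with drift $u$, where $\|u\|_{L^\infty L^6}$ and $\|\nabla u\|_{L^2L^2}$ are at most $\Lambda$. For $t_1<t_2$ put $\mathrm{err}:=C\Lambda^2(t_2-t_1)^{1/4}\sup_{[t_1,t_2]}\Theta(\omega_t)$. Then
\begin{align}
\int\rho_{x,\tau}\d\omega_{t_2}&\le\int\rho_{x,\tau+t_2-t_1}\d\omega_{t_1}+\mathrm{err}&&\text{for all }x\in\R^3,\ \tau>0,\label{huisken}\\
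1&\le\int\rho_{x,t_2-t_1}\d\omega_{t_1}+\mathrm{err}&&\text{for all }x\in\spt\omega_{t_2}.\label{clear}
\end{align}
In particular $\Theta(\omega_{t_2})\le2\Theta(\omega_{t_1})$ if $t_2-t_1\le C^{-1}\Lambda^{-8}$.
\end{lemma}

\begin{proof}
Take $\phi=\rho:=\rho_{x,\tau+t_2-t}$ in \eqref{brakke}. By Huisken's identity and \eqref{trace}, the inner integral equals
\[
-\int\rho\Big(\bH-\frac{\nabla^\perp\rho}\rho\Big)\cdot\Big(\bH-\frac{\nabla^\perp\rho}\rho+u\Big)\d\omega_t\le\frac14\int\rho|u|^2\d\omega_t\le C\Theta(\omega_t)\frac{\Lambda^{3/2}\|\nabla u\|_2^{1/2}}{(t_2-t)^{1/2}} .
\]
H\"older's inequality in time gives \eqref{huisken} and the last claim. Letting $\tau\to0$ gives \eqref{clear} when $t_2$ is admissible. For any other $t_2$, \eqref{brakke} shows that each point of $\spt\omega_{t_2}$ is a limit of points of $\spt\omega_t$ at admissible times $t\uparrow t_2$. So \eqref{clear} follows by continuity.
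\end{proof}

For the rest of this section we are in the setting of Theorem \ref{thm:drift}. By Lemma \ref{lem:huisken}, $\Theta(\omega_t)\le C(\Lambda)$ for all $t$. Constants may now depend on $\Lambda$.

\subsection{Evolution of the two-point functional}
Let $\kappa\in\{0,1\}$ and $w:=1-\kappa c$. For a kernel $G$ set
\[
\cF[G](t):=\iint G(z)\d\omega_t(x)\d\omega_t(y)-\kappa\iint G(z)\d\nabla\chi_t(x)\cdot\mathrm d\nabla\chi_t(y).
\]
At admissible times this equals $\iint wG$.

\begin{lemma}\label{lem:evol}
For $G=K_{s,\eps}$ and all $t_1<t_2$,
\begin{equation}\label{evol}
\cF[G]\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big\{\iint\big(-w\sigma^2\Delta G+Y\cdot\nabla G-2H^2G\big)+\cT_{s,\eps}(u)\Big\}\d t .
\end{equation}
Here $Y=-(2\kappa+wc)He-wc\,Ae+O(\sigma^2|A|)$ does not depend on $s$ or $\eps$, and
\[
\cT_{s,\eps}(u):=2\iint(u(x)\cdot p)\big((p-\kappa q)\cdot\nabla G-HG\big).
\]
\end{lemma}

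\begin{proof}
Put $V:=H+u\cdot p$. For time-independent $\phi$, the inner integral in \eqref{brakke} is $\int(p\cdot\nabla\phi-H\phi)V\d\mu_t$, and \eqref{transport} reads $\frac{\mathrm d}{\mathrm dt}\int\phi\chi_t=-\int\phi V\d\mu_t$. Since $G$ is even, for $t'<t''$ we have
\[
\cF[G]\Big|_{t'}^{t''}=\int G*(\omega_{t'}+\omega_{t''})\d(\omega_{t''}-\omega_{t'})+\kappa\int\Delta G*(\chi_{t'}+\chi_{t''})\,(\chi_{t''}-\chi_{t'})\d x .
\]
Use the two convolutions as test functions; the first is nonnegative. Sum over a partition of $[t_1,t_2]$ and let the mesh tend to zero. By \eqref{brakke}, $\omega_t$ is weakly continuous outside a countable set of times. Dominated convergence therefore gives
\[
\cF[G]\Big|_{t_1}^{t_2}\le2\int_{t_1}^{t_2}\!\!\iint V\big((p-\kappa q)\cdot\nabla G-HG\big)\d t .
\]
It remains to rewrite the part $2H(p-\kappa q)\cdot\nabla G$. We have
\[
2H(p-\kappa q)=2wc^2Hp-2\kappa He+2w\sigma^2Hp,
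\]
and we express $\iint2wc^2Hp\cdot\nabla G$ by \eqref{twopoint} with $X=\nabla G$.
\end{proof}

Set $I_{s,\eps}(t):=\iint_{|z|>\eps}\sigma^2\Delta K_s$, $I_s:=I_{s,0}$ and $\Div_pu:=(I-p\otimes p):\nabla u$. Incompressibility is used through the next lemma.

\begin{lemma}\label{lem:driftterm}
At every admissible time and for every divergence-free $u\in H^1(\R^3)$,
\begin{equation}\label{Tbound}
|\cT_{s,\eps}(u)|\le C\|u\|_{H^1}\big(I_{s,\eps}^{1/2}+\|A\|_{L^2(\mu)}\big).
\end{equation}
If moreover $u\in C_c^\infty$, then with $G=K_{s,\eps}$
\begin{equation}\label{Tsmooth}
\cT_{s,\eps}(u)=\iint\Big(w\,(u(x)-u(y))\cdot\nabla G+2G\big(\Div_pu+\kappa\,p\cdot(q\cdot\nabla)u\big)(x)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{trace} and density we may assume $u\in C_c^\infty$. Write $u=\curl\psi$ with $\psi=\curl(-\Delta)^{-1}u$, so that $\|\nabla\psi\|_{H^1}\le C\|u\|_{H^1}$. Put $\Psi:=\psi(x)-\psi(y)$, and let $f$ be the maximal function of $|\nabla\psi|$. Then $|\Psi|\le C|z|(f(x)+f(y))$. Moreover $f$ is continuous and $\|f\|_{H^1}\le C\|u\|_{H^1}$ by \cite{Kin}. From \eqref{trace} and \eqref{kernel} we get
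\begin{equation}\label{Psi}
\iint|z|^{-2}|\Psi|^2\widetilde K_s\le C\|u\|_{H^1}^2 .
\end{equation}

For constant $\xi$, the field $\xi\times p$ is orthogonal to $p$, and $\D\cdot(\xi\times p)=0$ because $A$ is symmetric. Hence $\int p\times\D\phi\d\mu=0$ for every $\phi$. Since $u\cdot p=(p\times\D)\cdot\Psi$, it follows that
\[
\iint(u\cdot p)(p-\kappa q)\cdot\nabla G=\iint\Psi\cdot(p\times A\nabla G)-\iint\Psi\cdot\big(p\times\nabla^2G\,(p-\kappa q)\big).
\]
When the two points are exchanged, $\Psi$ changes sign and $\nabla^2G$ does not. In the last integral we may therefore replace the tensor $p\otimes(p-\kappa q)$ by
\[
\tfrac12(p\otimes p-q\otimes q)-\tfrac\kappa2(p\otimes q-q\otimes p),
\]
whose norm is at most $C\sigma$. With \eqref{cutoff} we obtain
\[
|\cT_{s,\eps}(u)|\le C\iint_{|z|>\eps}\Big(\frac{|\Psi|}{|z|}N_s\big(\sigma+|z||A|\big)+|u||H|K_s\Big).
\]
Now \eqref{Tbound} follows from Cauchy--Schwarz, \eqref{kernel}, \eqref{Psi} and \eqref{trace}.

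For \eqref{Tsmooth}, fix $(y,q)$. The first variation formula for the field $Gu$, and the identity $\int p\cdot\curl_x(q\times Gu)\d\mu(x,p)=0$, give respectively
\begin{align*}
\int(u\cdot p)(p\cdot\nabla G-HG)\d\mu&=\int(u\cdot\nabla G+G\Div_pu)\d\mu,\\
\int(u\cdot p)\,q\cdot\nabla G\d\mu&=\int\big(c\,u\cdot\nabla G-G\,p\cdot(q\cdot\nabla)u\big)\d\mu .
\end{align*}
Integrate in $(y,q)$ and symmetrize the terms that contain $\nabla G$.
\end{proof}

\subsection{The multiplicity is locally constant: proof of (i)}
Take $\kappa=0$ and $[t_1,t_2]=[a,b]$ in \eqref{evol}. We have $0\le\cF[K_{s,\eps}]\le C\omega_t(\R^3)$ and $|Y|\le C\sigma|A|$. By \eqref{kernel}, \eqref{cutoff}, \eqref{Tbound} and Young's inequality,
\[
\frac12\int_a^bI_{s,\eps}\d t\le C\omega_a(\R^3)+C\int_a^b\Big(\|A\|_{L^2(\mu_t)}^2+\|u\|_{H^1}^2+\frac1{s\eps^3}\iint_{|z|<2\eps}\sigma^2\Big)\d t .
\]
The last term vanishes as $\eps\to0$, by Lemma \ref{lem:nocross} and dominated convergence. Thus
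\begin{equation}\label{Ibound}
\sup_{s>0}\int_a^bI_s\d t<\infty .
\end{equation}

Fix a radial function $0\le k\in C_c^\infty(B_1)$ with integral one over planes through the origin. Put $k_s:=s^{-2}k(\cdot/s)$ and, at a fixed admissible time, $\theta^s:=k_s*\omega$. Then $\theta^s\to\theta$ pointwise. Applying \eqref{ibp} in the variables $(y,q)$ gives $\nabla\theta^s(x)=\int(q\cdot\nabla k_s+H'k_s)\,q\d\mu(y,q)$. The tangential part of $q$ at $(x,p)$ is $e$, and $|q\cdot\nabla k_s|\le Cs^{-4}|q\cdot z|$. Hence
\begin{equation}\label{Dtheta}
|\D\theta^s|^2\le C\,i_s\,\eta_s,\qquad i_s:=s^{-4}\!\int_{|z|<s}\!\sigma^2\d\mu(y,q),\quad \eta_s:=\int_{|z|<s}\!\Big(\frac{|q\cdot z|^2}{s^4}+H'^2\Big)\d\mu(y,q).
\end{equation}
Both $i_s$ and $\eta_s$ are functions of $x$ alone. We have $\int i_s\d\omega\le CI_s$. The functions $\eta_s$ are uniformly bounded, and they tend to zero wherever $\omega$ has a tangent plane.

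By \eqref{Ibound} and Fatou's lemma, for a.e.\ $t$ there is a sequence $s\to0$ along which $I_s(t)$ is bounded. Along it $\D\theta^s\to0$ in $L^1(\mu)$. For $f\in C_c^\infty(\R)$ and a smooth field $Z$ we deduce
\[
\int f(\theta)(\Div_pZ+\bH\cdot Z)\d\mu=-\lim\int f'(\theta^s)\,Z\cdot\D\theta^s\d\mu=0 .
\]
Since $\theta$ is an integer almost everywhere, (i) follows.

\subsection{The monotonicity formula: proof of (ii)}
Now take $\kappa=1$. Let $\varrho_t$ be the weight of the measure $2\theta(x,-p)\mu_t$. Since $|\theta(x,p)-\theta(x,-p)|$ is the indicator of the reduced boundary $\partial^*E_t$,
\[
\varrho_t=(\theta^2-\one_{\partial^*E_t})\,\cH\llcorner\Sigma_t,\qquad M(t):=\varrho_t(\R^3).
\]
Up to null sets, $\partial^*E_t$ is the set where $\theta$ is odd. So the density of $\varrho_t$ is a function of $\theta$, and $M(t)=0$ if and only if $\omega_t=|\nabla\chi_t|$. Note also that $\varrho_t\le C\omega_t$.

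We let first $\eps\to0$ and then $s\to0$ in \eqref{evol}. Apart from the drift term, the first limit just replaces $G$ by $K_s$. This follows from \eqref{cutoff}, Lemma \ref{lem:nocross} and \eqref{Ibound}. For the second limit, recall that at $\mu$-a.e.\ $(x,p)$ the dilations of $\mu$ converge to the plane $p^\perp$, with multiplicity $\theta(x,p)$ for $c=1$ and $\theta(x,-p)$ for $c=-1$.

\smallskip
\emph{The functional.} At admissible times $\cF[K_s](t)\to M(t)$ by \eqref{moments}. At time $a$, with $n$ the normal of $\partial^*E_a$,
\[
\cF[K_s](a)\le C(\omega_a-|\nabla\chi_a|)(\R^3)+\iint K_s\,\big(1-n(x)\cdot n(y)\big)\d|\nabla\chi_a|\d|\nabla\chi_a| .
\]
The last integral tends to zero by dominated convergence. We call the first term on the right $M_a$.

\smallskip
\emph{The drift.} If $u$ is smooth and compactly supported, \eqref{Tsmooth}, \eqref{moments} and the identity $p\cdot(p\cdot\nabla)u=-\Div_pu$ give
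\[
\lim_{s\to0}\lim_{\eps\to0}\int_{t_1}^{t_2}\cT_{s,\eps}(u)\d t=\int_{t_1}^{t_2}\!\!\int\Div_pu\d\varrho_t\d t=-\int_{t_1}^{t_2}\!\!\int\bH\cdot u\d\varrho_t\d t .
\]
The last equality uses (i). By \eqref{Tbound} and \eqref{Ibound}, the linear maps $u\mapsto\int\cT_{s,\eps}(u)\d t$ are uniformly bounded on the divergence-free fields of $L^2H^1$. By density, $\int\cT_{s,\eps}(u)\d t$ converges to the last expression for our $u$ as well.

\smallskip
\emph{The curvature terms.} First, $\iint2H^2K_s\to\int2\theta H^2\d\mu$, with a majorant which is integrable in time. For the other two terms let $R>1$, and let $U$ be the set where $s/R<|z|<Rs$ and $|e-cAz|<s$. On $U$ we have $\sigma\le(1+R|A|)s$, and so
\[
|Y\cdot\nabla K_s|+\sigma^2\Delta K_s\le C_Rs^{-2}(1+|A|^2).
\]
By \eqref{apdiff} and dominated convergence, the limits of the integrals over $U$ are computed by setting $c=\pm1$ and $e=cAz$ and integrating over an annulus in $p^\perp$. With these values $Y$ becomes $-2HAz$ for $c=1$ and $-2A^2z$ for $c=-1$. Outside $U$, by \eqref{kernel},
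\[
\int\!\!\iint_{U^c}|Y\cdot\nabla K_s|\d t\le C\Big(\int I_s\d t\Big)^{1/2}\Big(\int\!\!\iint_{U^c}|A|^2\widetilde K_s\d t\Big)^{1/2}.
\]
By \eqref{Ibound} and \eqref{apdiff}, the upper limit of this as $s\to0$ is $O(R^{-1/4})$. We let $R\to\infty$ and use \eqref{moments}:
\begin{align}
\lim_{s\to0}\int\!\!\iint Y\cdot\nabla K_s\d t&=\int\!\!\int\big(2\theta(x,p)H^2+2\theta(x,-p)|A|^2\big)\d\mu_t\d t,\notag\\
\liminf_{s\to0}\int\!\!\iint(1-c)\sigma^2\Delta K_s\d t&\ge\int\!\!\int|A|^2\d\varrho_t\d t .\label{fatou}
\end{align}

Collecting these limits, we find for admissible times $t_1<t_2$ that
\begin{equation}\label{main}
M\Big|_{t_1}^{t_2}+\limsup_{s\to0}\int_{t_1}^{t_2}\!\!\iint(1-c)\sigma^2\Delta K_s\d t\le\int_{t_1}^{t_2}\!\!\int\big(|A|^2-\bH\cdot(\bH+u)\big)\d\varrho_t\d t .
\end{equation}
The same holds for $t_1=a$ with $M_a$ in place of $M(a)$. By \eqref{fatou} the term $|A|^2$ is absorbed on the left.

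Let $\beta(t):=\int|u|^4\d\varrho_t$, so that $\int_a^b\beta\le C(\Lambda)$ by \eqref{trace}. If $M(t)>0$, some set $\{\theta=l\}$ with $l\ge2$ has positive area. By (i) and \eqref{willmore} we then have $\int|\bH|^2\d\varrho_t\ge16\pi$. Therefore
\begin{equation}\label{ode}
M\Big|_{t_1}^{t_2}\le\frac12\int_{t_1}^{t_2}\Big(-\int|\bH|^2\d\varrho_t+\sqrt{\beta M}\Big)\d t\le\int_{t_1}^{t_2}\big(-\one_{\{M>0\}}+\beta M\big)\d t .
\end{equation}
Gronwall's lemma from $t_1=a$ gives $M\le CM_a$ a.e., and then $|\{M>0\}|\le CM_a$. Applied from any admissible time at which $M$ vanishes, it gives $M=0$ at almost all later times. This proves (ii).

\subsection{Absence of touching points}

\begin{lemma}\label{lem:touch}
For a.e.\ $t\in(a',b)$ we have $\theta=1$ at every point of $\Sigma_t$.
\end{lemma}

\begin{proof}
Put $\ell(p,q):=(1-c)\sigma^2$ and $J_s(t):=s^{-4}\iint_{|z|<s}\ell$. Since $\varrho_t=0$, \eqref{main} shows that $J_s\to0$ in $L^1_{\rm loc}(a',b)$. Choose $L>2$ so large that $k_L$ has integral greater than $\frac9{10}$ over every plane within distance $2$ of the origin. Put $s_j:=L^{-j}$. By Fatou's lemma, for a.e.\ $t\in(a',b)$,
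\begin{equation}\label{cesaro}
\liminf_{N\to\infty}\frac1N\sum_{j\le N}J_{3s_j}(t)=0 .
\end{equation}
Fix such a time, admissible and with $\theta=1$ a.e. Constants may now depend on it. By Lemma \ref{lem:blowup} and an argument by contradiction, there is $\bar s>0$ such that, whenever $x\in\Sigma$, $s<\bar s$ and $\theta^s(x)>\frac54$:
\begin{itemize}
\item[(a)] $\theta^{Ls}>\frac74$ on $B_s(x)$;
\item[(b)] for some unit vector $n$ and both signs, $\mu(B_{2s}(x)\times\{|q\mp n|<\frac1{10}\})\ge s^2$.
\end{itemize}
Indeed, in the limit the planes that meet $B_1$ have total multiplicity at least two.

Suppose that $\theta(x_0)>1$ for some $x_0$. Then $\theta(x_0)\ge2$ by Lemma \ref{lem:blowup}. Let $\Omega_j:=\Sigma\cap\{\theta^{s_j}>\frac54\}$ and $m_j:=\omega(\Omega_j)$. We have $m_j\to0$ because $\theta=1$ a.e. For large $j$, (a) gives
\[
\Omega_{j+1}\cup\big(\Sigma\cap B_{s_{j+1}}(x_0)\big)\subset\Sigma\cap\{\theta^{s_j}>\tfrac74\}\subset\Omega_j .
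\]
So $m_j$ is eventually nonincreasing and $m_j\ge L^{-2j-2}$. It follows that the indices $j$ with $m_{j+1}\ge L^{-4}m_j$ have lower density at least $\frac12$ in $\mathbb N$.

Apply the Michael--Simon inequality \cite{MS} to $f(\theta^{s_j})$, where $f$ is smooth, vanishes below $\frac54$ and equals $1$ above $\frac74$. With \eqref{Dtheta} we get
\[
m_{j+1}\le C\Big(\int_{\Omega_j}(|\D\theta^{s_j}|+|\bH|)\d\omega\Big)^2\le Cm_j\int_{\Omega_j}(i_{s_j}+|\bH|^2)\d\omega .
\]
Since $\int_{\Omega_j}|\bH|^2\d\omega\to0$, we have $\int_{\Omega_j}i_{s_j}\d\omega\ge C^{-1}$ for a set of indices of lower density at least $\frac12$. This contradicts \eqref{cesaro} once we show that
\begin{equation}\label{opposite}
\int_{\Omega_j}i_{s_j}\d\omega\le CJ_{3s_j}.
\end{equation}

Let $s=s_j$, $x\in\Omega_j$ and $|x-y|<s$. If $c\le\frac9{10}$, then $\sigma^2\le10\,\ell(p,q)$. Otherwise $|p-q|<\frac12$. In that case choose the sign in (b) so that $\pm n\cdot p\le0$. Every $(y',q')$ in the corresponding set has $p\cdot q'\le\frac1{10}$ and $q\cdot q'\le\frac35$. The function $\sigma=|p\otimes p-q\otimes q|/\sqrt2$ satisfies the triangle inequality, so $\sigma^2\le C(\ell(p,q')+\ell(q,q'))$. In both cases
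\[
\sigma^2\le C\ell(p,q)+Cs^{-2}\int_{|x-y'|<2s}\big(\ell(p,q')+\ell(q,q')\big)\d\mu(y',q').
\]
Integrating over $(x,p)$ and $(y,q)$ and using $\Theta(\omega)<\infty$ gives \eqref{opposite}.
\end{proof}

\subsection{Regularity: proof of (iii)}
Let $t_0\in(a',b)$ be an admissible time as in Lemma \ref{lem:touch}. Take $x_j\in\Sigma_{t_0}$ and $s_j\to0$, and rescale the flow parabolically about $(x_j,t_0)$. By Lemma \ref{lem:blowup}, along a subsequence the initial measures converge to a plane $P$ of multiplicity one, and the initial phases converge to a half-space.

We have $\int_P\rho_{x,\tau}=\exp(-\dist(x,P)^2/4\tau)$. So \eqref{clear} forces the rescaled supports to lie in smaller and smaller neighborhoods of $P$, locally uniformly for nonnegative times. Away from the supports $\chi_t$ is locally constant in space, and it is continuous in time. Hence the rescaled phases converge to the same half-space at every nonnegative time. Any limit of the rescaled measures is then at least $\cH\llcorner P$. By \eqref{huisken} it has $\Theta\le1$, so it equals $\cH\llcorner P$.

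By \eqref{trace} and (ii) we may apply (R2). The sequences were arbitrary, so the following holds for all $x\in\Sigma_{t_0}$ and all small $s$. For $t$ near $t_0+s^2$, the set $\spt\omega_t\cap B_{s/4}(x)$ is a $C^{1,1/4}$ graph separating the two phases. These balls cover $\spt\omega_t$. Indeed, \eqref{clear} and the bound on $\Theta$ place this set within distance $Cs$ of $\Sigma_{t_0}$, and the blow-up above improves the distance to $o(s)$.

Thus $\Gamma_t:=\spt\omega_t$ is a $C^{1,1/4}$ family of closed embedded surfaces on some interval $(t_0,t_0+\tau)$, and $|\nabla\chi_t|=\cH\llcorner\Gamma_t$ there. The equality $\omega_t=|\nabla\chi_t|$ extends from almost all times of this interval to all of them, by \eqref{brakke} with $t_1\uparrow t$. If $\Sigma_{t_0}$ is empty, the flow stays empty by \eqref{clear}.

Almost every $t_0\in(a',b)$ is therefore the left endpoint of an open interval of such times. Only countably many left endpoints can lie outside the union of these intervals. This proves (iii) and Theorem \ref{thm:drift}. \qed

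\section{Proof of Theorem \ref{thm:ns}}\label{sec:ns}

\subsection{A compactness lemma}
The following is a variant of an argument in \cite{MR}.

\begin{lemma}\label{lem:compact}
Let $(\chi^m_t,\omega^m_t)_{t\in(0,T)}$ have uniformly bounded mass, with $\int_0^T\cW_g(\chi^m_t,\omega^m_t)\d t\le C$. Suppose that $\chi^m_t\to\chi_t$ in $L^1_{\rm loc}$ and $\omega^m_t\rightharpoonup\omega_t$ for a.e.\ $t$. Then $\cW_g(\chi_t,\omega_t)\le\liminf_m\cW_g(\chi^m_t,\omega^m_t)$ for a.e.\ $t$. For $\phi\in C_c(\R^3\times\mathbb S^2\times[0,T])$,
\[
\int\phi\d\mu^m_t\to\int\phi\d\mu_t\qquad\text{and}\qquad\int\phi H^m\d\mu^m_t\to\int\phi H\d\mu_t\qquad\text{in }L^1(0,T).
\]
If $\phi\ge0$, then $\int_0^T\!\int\phi H^2\d\mu_t\d t$ is lower semicontinuous along the sequence.
\end{lemma}

\begin{proof}
Fix $t$ and a subsequence along which $\cW_g$ is bounded. A diagonal sequence of approximating smooth sets has bounded area and bounded $\int H^2$. Its boundaries therefore have a bounded number of components, of bounded diameter. Discarding those that leave every ball proves the first claim.

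Along the same subsequence, the compactness and uniqueness in Lemma \ref{lem:struct} give $\mu^m_t\rightharpoonup\mu_t$ and $A^m\mu^m_t\rightharpoonup A\mu_t$. Hence the two differences, multiplied by the indicator of $\{t:\cW_g(\chi^m_t,\omega^m_t)\le R\}$, tend to zero boundedly almost everywhere. The remaining times have measure at most $C/R$ and contribute $O(R^{-1/2})$. Lower semicontinuity follows by duality.
\end{proof}

\subsection{The splitting scheme}
Let $\cJ$ be the convolution with an even probability density in $C_c^\infty(\R^3)$.

\begin{proposition}\label{prop:split}
Let $E_0$ be a smooth set of genus at most $g$ and let $v_0\in L^2_\sigma$. There are a solution $v\in C([0,\infty);L^2_\sigma)$ of
\begin{equation}\label{reg}
\partial_tv+\bP\Div(v\otimes\cJ v)-\Delta v=\bP\cJ(\bH\omega_t),\qquad v(0)=v_0,
\end{equation}
and a family $(\chi_t,\omega_t)$ starting from $(\chi_{E_0},|\nabla\chi_{E_0}|)$ which is a flow with drift $\cJ v$ on every interval $[0,T]$. For all $t$ they satisfy
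\begin{equation}\label{energyW}
\frac12\|v(t)\|_2^2+\omega_t(\R^3)+\int_0^t\big(\|\nabla v\|_2^2+\cW_g(\chi_{t'},\omega_{t'})\big)\d t'\le\cE:=\frac12\|v_0\|_2^2+\omega_0(\R^3).
\end{equation}
Here $\Div(v\otimes\cJ v)=(\cJ v\cdot\nabla)v$.
\end{proposition}

\begin{proof}
Fix $0<h<1$ and put $t_0=0$. Suppose that at time $t_k$ we have a smooth set $E_k$ of genus at most $g$ and a velocity $v^h(t_k)$, with total energy at most $\cE$.

\smallskip
\emph{Curvature step.} Run the flow (R1) from $E_k$. Let $f(\tau)$ be the integral of $H^2$ over its time-$\tau$ slice, and $F(\tau):=\int_0^\tau f\le\cE$. There is a smooth time $h_k\in(h,h+\sqrt{(\cE+1)h})$ with
\begin{equation}\label{goodtime}
h_kf(h_k)\le2F(h_k)+h_k .
\end{equation}
Otherwise $(F/\tau^2)'>\tau^{-2}$ a.e.\ on this interval, and at its right end $F\ge\tau(\tau-h)/h>\cE$. Set $t_{k+1}:=t_k+h_k$. On $[t_k,t_{k+1})$ let $(\chi^h_t,\omega^h_t)$ be this flow at time $t-t_k$, and let $\widetilde E_k$ be the smooth set reached at time $h_k$.

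\smallskip
\emph{Transport step.} On $[t_k,t_{k+1}]$ solve \eqref{reg} for $v^h$ with the curvature force of the surface $\partial X_t(\widetilde E_k)$. Here $X_t$ is the flow of $u^h:=\cJ v^h$ with $X_{t_k}=\mathrm{id}$. The mollified force depends in a locally Lipschitz way on $X_t\in C^1$, and $X$ in the same way on $v^h\in L^1L^2$. So a local solution exists by contraction. The work of the force cancels the change of area:
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\|v^h\|_2^2+\cH(\partial X_t(\widetilde E_k))\Big)=-\|\nabla v^h\|_2^2 .
\]
Hence the solution exists on the whole step. Put $E_{k+1}:=X_{t_{k+1}}(\widetilde E_k)$, which is a smooth set of genus at most $g$.

\smallskip
\emph{The limit $h\to0$.} By construction \eqref{energyW} holds at the times $t_k$, and all spatial derivatives of $u^h$ are bounded uniformly in $h$. By \eqref{goodtime}, $\sum_kh_k\int_{\partial\widetilde E_k}H^2$ is bounded on bounded time intervals. Within each step, \eqref{transport} and \eqref{brakke} hold without drift. For smooth $\phi$, the integrals $\int\phi\chi^h_t$ and $\int\phi\d\omega^h_t$ jump at $t_{k+1}$ by
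\begin{equation}\label{jumps}
\int_{t_k}^{t_{k+1}}\!\!\int_{\widetilde E_k}u^h\cdot\nabla\phi\qquad\text{and}\qquad\int_{t_k}^{t_{k+1}}\!\!\int_{\partial\widetilde E_k}\big(u^h\cdot\nabla\phi+\phi\Div_nu^h\big),
\end{equation}
up to errors $O(h_k^2)$. The force in the transport step differs from that of $\partial\widetilde E_k$ by $O(h_k)$ in $L^2$.

For $0\le\phi\in C_c^\infty(\R^3)$ and $t'<t''\le T$ we deduce
\[
\int\phi\d\omega^h_t\Big|_{t'}^{t''}\le C_\phi(t''-t'+\sqrt h),\qquad \|\chi^h_{t''}-\chi^h_{t'}\|_1\le C_T(\sqrt{t''-t'}+\sqrt h).
\]
The sets stay in a fixed ball for $t\le T$. By the theorems of Helly and Arzel\`a--Ascoli, along a subsequence $\omega^h_t\rightharpoonup\omega_t$ and $\chi^h_t\to\chi_t$ for every $t$. The piecewise constant family $\widetilde E_k$ has the same limit at all continuity times of $\omega_t$. By the Aubin--Lions lemma, $v^h\to v$ in $L^2_{\rm loc}$ and in $C_w([0,T];L^2)$. Hence $u^h\to\cJ v$ locally uniformly, with its spatial derivatives.

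Lemma \ref{lem:compact} applies to both families. We can thus pass to the limit in the curvature steps, in the sums of the jumps \eqref{jumps}, and in the force. Since
\[
\int(u\cdot\nabla\phi+\phi\Div_pu)\d\mu=\int(\nabla\phi-\phi\bH)\cdot u^\perp\d\omega,
\]
we obtain \eqref{transport}, \eqref{brakke} and \eqref{reg}. At the discrete level \eqref{energyW} holds for all $t$ up to $O(\sqrt h)$, so it holds in the limit. Finally, the drift is bounded. The first inequality in the proof of Lemma \ref{lem:huisken} and Gronwall's lemma show that $\Theta(\omega_t)$ is locally bounded in time.
\end{proof}

\subsection{Removing the mollifier}

\begin{proposition}\label{prop:limit}
Let $v_0\in L^2_\sigma$. Let $E^m$ be smooth sets of genus at most $g$ in a fixed ball, with $\chi_{E^m}\to\chi_0$ in $L^1$ and $|\nabla\chi_{E^m}|\rightharpoonup\omega_0$. There is a triple $(\chi,\omega,v)$ which satisfies (1) and (2) of Definition \ref{def:sol}, as well as \eqref{energyW} for a.e.\ $t$, and has the following properties.
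\begin{itemize}
\item[(a)] Almost every time has a neighborhood on which $v\in L^\infty L^6$ and $(\chi,\omega)$ is a flow with drift $v$.
\item[(b)] Suppose that $1$, $\cE$, $\|v_0\|_6$ and $\sup_m\Theta(|\nabla\chi_{E^m}|)$ are less than $\Lambda$. Then $T^*>\tau$ and $\|v\|_6\le2\Lambda$ on $[0,\tau]$, where $\tau=\tau(\Lambda)>0$. For every $T<T^*$, $(\chi,\omega)$ is a flow with drift $v$ on $[0,T]$ starting from $(\chi_0,\omega_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $(\chi^m,\omega^m,v^m)$ be given by Proposition \ref{prop:split} for $E^m$ and a mollifier $\cJ_m$ of radius $1/m$.

\smallskip
\emph{Step 1: short-time bounds.} We have $\bH\omega=\Div\mathbf S$, where $\mathbf S:=\int(I-p\otimes p)\d\mu(\cdot,p)$. Interpolate between $\|\mathrm e^{\tau\Delta}\omega\|_\infty\le\tau^{-1/2}\Theta(\omega)$ and $\|\mathrm e^{\tau\Delta}\omega\|_1=\omega(\R^3)$. For $3\le q<\infty$ the heat kernel estimates then give
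\begin{equation}\label{smoothing}
\begin{aligned}
\|\mathrm e^{\tau\Delta}\bP\Div\mathbf S\|_q&\le C\tau^{-1+\frac1{2q}}\,\Theta(\omega)^{1-\frac1q}\omega(\R^3)^{\frac1q},\\
\|\mathrm e^{\tau\Delta}\bP\Div(v\otimes u)\|_q&\le C\tau^{-1+\frac3{2q}}\|v\|_6\|u\|_6 .
\end{aligned}
\end{equation}
Suppose that $\Lambda\ge1$ bounds the initial energy, $\|v^m(t_1)\|_6$ and $\Theta(\omega^m_{t_1})$. The regularized velocity is continuous in $L^6$ for $t\ge t_1$. As long as $\|v^m\|_6\le2\Lambda$ and $t-t_1\le C^{-1}\Lambda^{-8}$, Lemma \ref{lem:huisken} gives $\Theta(\omega^m_t)\le2\Lambda$. Duhamel's formula then gives
\[
\|v^m(t)\|_6\le\Lambda+C\Lambda^2(t-t_1)^{1/4}+C\Lambda(t-t_1)^{1/12}.
\]
By continuity there is $\tau(\Lambda)>0$ such that
\begin{equation}\label{epoch}
\|v^m(t)\|_6\le2\Lambda\quad\text{and}\quad\Theta(\omega^m_t)\le2\Lambda\qquad\text{for }t_1\le t\le t_1+2\tau(\Lambda).
\end{equation}

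\smallskip
\emph{Step 2: epochs.} For large integers $\lambda$ let $G^m_\lambda$ be the closure of $\{t:\|v^m(t)\|_6+\Theta(\omega^m_t)\le\lambda\}$. By \eqref{willmore}, \eqref{energyW} and Sobolev's inequality, its complement in $[0,\infty)$ has measure at most $C/\lambda$. Pass to a subsequence along which $G^m_\lambda$ converges in the sense of Kuratowski to a closed set $G_\lambda$, for every $\lambda$. By Fatou's lemma the complement of $G_\lambda$ has measure at most $C/\lambda$. The open set
\[
O:=\bigcup_\lambda\bigcup_{t\in G_\lambda}(t,t+2\tau(\lambda))
\]
contains each $G_\lambda$ up to countably many points, so it has full measure. By \eqref{epoch}, $\|v^m\|_6$ and $\Theta(\omega^m_t)$ are bounded on each compact subset of $O$, uniformly for large $m$. In case (b) the same holds on $O\cup\{0\}$.

\smallskip
\emph{Step 3: the limit.} By \eqref{energyW} and the equations, $\partial_tv^m$ and $\partial_t\chi^m$ are bounded in $L^2(0,T;H^{-3})$. Along a subsequence, $v^m\to v$ in $L^2_{\rm loc}$ and in $C_w([0,T];L^2)$, and $\chi^m\to\chi$ in $C([0,T];L^1_{\rm loc})$. On the compact sets of Step 2, \eqref{brakke} and \eqref{trace} bound the variation of $t\mapsto\int\phi\d\omega^m_t$. So we may assume that $\omega^m_t\rightharpoonup\omega_t$ for all $t\in O$. Lemma \ref{lem:compact} now gives both equations and \eqref{energyW}.

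On the same compact sets we can pass to the limit in \eqref{brakke}. Only the terms with $\cJ_mv^m$ need an argument. Replace this field by a smooth $\bar v$ close to $v$ in $L^2H^1$, for which Lemma \ref{lem:compact} applies. The error is small by the first inequality in \eqref{trace}, applied to a cutoff of $\cJ_mv^m-\bar v$, which is bounded in $L^2H^1$ and small in $L^2L^2$. This proves (a).

\smallskip
\emph{Step 4: continuation.} In case (b), the bound on $[0,\tau]$ follows from \eqref{epoch}. Let $(0,T_1)$ be the first component of $O$. It remains to show that $T_1\ge T^*$.

Fix $T<T_1$. Applying \eqref{clear} on finitely many short intervals, we see that the measures $\omega^m_t$, $t\le T$, are supported in a fixed ball. By Lemma \ref{lem:compact}, $\mathrm e^{\tau\Delta}(\cJ_m\mathbf S^m_t-\mathbf S_t)\to0$ in $L^1(0,T;L^6)$ for each $\tau>0$. Together with \eqref{smoothing}, this shows that the Duhamel integrals of the forces converge in $L^6$, uniformly on $[0,T]$. Also $\cJ_mv\to v$ in $L^q(0,T;L^6)$ for every finite $q$. Hence
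\[
\|(v^m-v)(t)\|_6\le o(1)+C\int_0^t(t-t')^{-3/4}\|(v^m-v)(t')\|_6\d t',
\]
and $v^m\to v$ in $L^6$ uniformly on $[0,T]$.

Suppose that $T_1<T^*$. Then $\limsup_m\sup_{[0,T]}\|v^m\|_6$ is bounded independently of $T<T_1$. By Lemma \ref{lem:huisken} so is $\limsup_m\Theta(\omega^m_T)$. Thus $[0,T_1)\subset G_\lambda$ for some $\lambda$. This gives $T_1\in O$, a contradiction.
\end{proof}

\subsection{Regular times}

\begin{lemma}\label{lem:boot}
Let $(\chi,\omega,v)$ be as in Proposition \ref{prop:limit}. Consider an interval on which $v\in L^\infty L^6$ and $(\chi,\omega)$ is a flow with drift $v$. Then all times in the open set of Theorem \ref{thm:drift}(iii) are regular.
\end{lemma}

\begin{proof}
We work on compact subintervals of this set, which we shrink finitely many times. By \eqref{smoothing} and Duhamel's formula, $v\in L^\infty L^{12}$.

The kernel of $\mathrm e^{\tau\Delta}\bP\Div$ is bounded by $C(|x|+\sqrt\tau)^{-4}$. Its gradient and its time derivative obey the same bound with exponents $-5$ and $-6$. Consequently the Duhamel integral of $\bP\Div F$ is bounded and of class $C^{0,\alpha}$, for $0<\alpha<1$, provided that
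\begin{equation}\label{morrey}
\int_{B_r(x)}|F(\cdot,t)|\le Cr^{2+\alpha}\qquad\text{for all }x,r,t.
\end{equation}
Suppose that $n$ is $C^{0,\alpha}$ on $\Gamma_t$. Take a compactly supported Whitney extension $\tilde n$ with $|\nabla\tilde n|\le C\dist(\cdot,\Gamma_t)^{\alpha-1}$. For divergence-free $Z$, summing over repeated indices,
\[
\int_{\Gamma_t}\bH\cdot Z=\int_{\Gamma_t}n_i\tilde n_j\partial_jZ_i=-\int\chi\,\partial_i\tilde n_j\,\partial_jZ_i\d x .
\]
Up to a gradient, the force is thus the divergence of a field which satisfies \eqref{morrey}. For $\alpha=\frac14$ the field $v\otimes v$ satisfies \eqref{morrey} too. Hence $v$ is bounded and $C^{0,1/4}$. By (R2) the interface is $C^{2,1/4}$ and \eqref{mcf} holds pointwise. The same argument now applies with any $\alpha<1$, so the interface is $C^{2,\alpha}$.

Let $\widetilde H$ be a compactly supported Whitney extension of $H$. Then $\nabla\widetilde H\in L^q$ for all $q<\infty$, and
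\[
\bH\omega_t=\nabla(\widetilde H\chi)-\chi\nabla\widetilde H .
\]
Maximal regularity for the heat equation gives first $\nabla v\in L^q$, and then $\partial_tv,\nabla^2v\in L^q$, for $2\le q<\infty$. The pressure is $\widetilde H\chi$ plus a function with gradient in $L^q$. In particular $v\in C^{1,\alpha}$ for all $\alpha<1$. Schauder estimates for \eqref{mcf}, written for graphs, show that the interface is $C^{3,\alpha}$.
\end{proof}

\subsection{Removing hidden layers}
The next lemma lets us restart the construction with the same phase, almost no hidden area, and finite genus.

\begin{lemma}\label{lem:surgery}
Let $\cW_g(\chi,\omega)<\lambda$, and suppose that $\cH\llcorner\Sigma$ has generalized mean curvature $\bH$. For every $\eta>0$ there are smooth sets $E'_j$ of uniformly bounded genus, in a fixed ball, such that $\chi_{E'_j}\to\chi$ in $L^1$ and
\[
\Theta(|\nabla\chi_{E'_j}|)\le C\lambda,\qquad \limsup_j\cH(\partial E'_j)\le\min\{|\nabla\chi|(\R^3)+\eta,\ \omega(\R^3)\}.
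\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
Take $E_j$ as in Definition \ref{def:adm}, with boundaries $\Gamma_j$ satisfying $\int_{\Gamma_j}H^2\le\lambda$. By \eqref{willmore}, these surfaces and $\omega$ have $\Theta\le C\lambda$. If $\omega=|\nabla\chi|$, we take $E'_j=E_j$. Otherwise we decrease $\eta$ so that the minimum is attained by its first entry. We may assume that $|A|^2\cH\llcorner\Gamma_j$ converges to a finite measure $\nu$. Let $\gamma>0$ be small.

\smallskip
\emph{Good balls.} At $\omega$-a.e.\ $x$, the measure $\nu$ has no atom, $\cH\llcorner\Sigma$ has density one, and $\omega$ has a tangent plane $P\ni x$. Write $B_r=B_r(x)$. For all small $r$ the following holds.
\begin{itemize}
\item[(a)] $\omega(B_r)\ge r^2$ and $\omega(\overline B_r\setminus B_{(1-\gamma)r})\le3\gamma\,\omega(B_r)$.
\item[(b)] For $y\in\Sigma\cap B_{3r}$ and $s\le4r$, the set $\Sigma\cap B_s(y)$ is within Hausdorff distance $\gamma s$ of a flat disc of radius $s$ centered at $y$. For $y=x$ this disc lies in $P$. This follows from Lemma \ref{lem:blowup}.
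\item[(c)] The sets $\Gamma_j\cap\overline B_{3r}$ accumulate only on $\Sigma$. This follows from \eqref{simon}, since $\nu(\overline B_{4r})$ is small.
\item[(d)] For large $j$ there are radii $r_j\in((1-\gamma)r,r)$ and $r'_j\in(\frac54r,\frac32r)$ whose spheres are transversal to $\Gamma_j$. In each of the two balls, $\Gamma_j$ is a disjoint union of at most $C\lambda$ discs. Each disc of the larger ball has area at most $(1+\gamma)\pi r^2$ inside $B_r$. This is (R3) in $B_{3r}$, with a parameter much smaller than $\gamma$.
\end{itemize}

\smallskip
\emph{Surgery in one ball.} We call \emph{caps} the two components of $B_{r'_j}\cap\{\dist(\cdot,P)>5\gamma r\}$. For large $j$ they miss $\Gamma_j$, and $\chi_{E_j}=\chi$ is constant on each of them. Define $\hat\chi_j$ on $B_{r'_j}$ as follows. If the two constants agree, $\hat\chi_j$ is that constant. Otherwise some of the discs separate the caps. Let $D$ be the one among them that borders the component of $B_{r'_j}\setminus\Gamma_j$ containing the first cap. On each side of $D$, give $\hat\chi_j$ the value of the cap on that side. In both cases $\hat\chi_j=\chi_{E_j}$ on the components that contain a cap. In the second case the equality also holds near $D$.

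Every point of $B_r\setminus\Sigma$ can be joined to a cap within $B_{5r/4}\setminus\Sigma$. Indeed, suppose that its distance $d$ from $\Sigma$ is at most $10\gamma r$. Use (b) with $s=10d$ at the nearest point of $\Sigma$, and move by $2d$ away from the approximating disc. This at least doubles the distance. After a total displacement of at most $C\gamma r$ the distance exceeds $10\gamma r$, and then the point lies in a cap. By (c) the path misses $\Gamma_j$ for large $j$. Hence $\hat\chi_j-\chi_{E_j}\to0$ in $L^1(B_r)$.

Now replace $\chi_{E_j}$ by $\hat\chi_j$ in the smaller ball $B_{r_j}$. The new boundary consists of $\Gamma_j\setminus B_{r_j}$, possibly of $D\cap B_{r_j}$, and of a part of $\partial B_{r_j}$. This last part has area at most $C\gamma r^2$ and is bounded by at most $C\lambda$ circles. Nothing was changed near $D$, so the new boundary is a closed embedded surface, smooth up to edges along these circles. Its Euler characteristic and its number of components have changed by at most $C\lambda$. If the caps have different values, then $|\nabla\chi|(B_r)\ge(1-C\gamma)\pi r^2$. So in both cases the new area in $\overline B_{r_j}$ is at most $|\nabla\chi|(B_r)+C\gamma r^2$.

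\smallskip
\emph{Covering.} By the Besicovitch--Vitali theorem, finitely many disjoint closed good balls cover all of $\omega$ except for mass $\gamma$. Operate in each of them. By (a), the upper limit of the total area is at most $|\nabla\chi|(\R^3)+C\gamma\,\omega(\R^3)+\gamma$. The genus is bounded independently of $j$.

To estimate $\Theta$, consider any ball of radius $R$. It meets at most $C$ good balls of radius $r\ge R$, since they are disjoint, and each of their spheres contributes area at most $CR^2$. The smaller good balls that it meets satisfy $\sum r^2\le C\lambda R^2$ by (a). So $\Theta\le C\lambda$. Finally we round off the edges on a scale which tends to zero fast enough. This keeps the topology and the bounds, and gives the sets $E'_j$ when $\gamma$ is small.
\end{proof}

\subsection{Conclusion}
A bounded Lipschitz domain can be approximated by smooth sets with homeomorphic, uniformly Lipschitz boundaries whose areas converge \cite[Theorem 1.12]{Ver}. Apply Proposition \ref{prop:limit} to these sets, so that $\omega_0=|\nabla\chi_0|$. Put $a_0:=0$ and $b_0:=T^*$.

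If $v_0\notin L^6$, then $T^*=0$ by weak continuity. If $v_0\in L^6$, then $T^*>0$, and Theorem \ref{thm:drift} applies with $a'=0$ on $[0,T]$ for each $T<T^*$. Together with Lemma \ref{lem:boot} this proves (ii). Property (iii) follows from Proposition \ref{prop:limit}(a) and Theorem \ref{thm:drift}(i). If $T^*=\infty$ we are done.

Otherwise fix $\lambda>2\cE_0/\delta$. Suppose that we have a triple on $[a_j,\infty)$ given by Proposition \ref{prop:limit}, with genus bound $g_j$ and initial energy $\cE_j\le\cE_0$. Suppose also that, for some $b_j\ge a_j$, the times in $(a_j,b_j)$ which are not regular have measure at most $2^{-j-3}\delta$. Let $c_j$ be the essential infimum of the set
\[
\{t>b_j:\ \|\nabla v(t)\|_2^2+\cW_{g_j}(\chi_t,\omega_t)<\lambda\}.
\]
It is finite by \eqref{energyW}. Choose $a_{j+1}\in(c_j,c_j+2^{-j-3}\delta)$ in this set, such that \eqref{energyW} and the conclusion of Theorem \ref{thm:drift}(i) hold at $a_{j+1}$.

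Apply Lemma \ref{lem:surgery} at this time. Restart Proposition \ref{prop:limit} from $v(a_{j+1})$ and a subsequence of the resulting sets. The new initial energy satisfies
\begin{equation}\label{drop}
\cE_{j+1}\le\cE_j-\int_{a_j}^{a_{j+1}}\big(\|\nabla v\|_2^2+\cW_{g_j}\big)\d t\le\cE_j-\lambda(c_j-b_j).
\end{equation}
Part (b) of the proposition applies with $\Lambda=C(1+\lambda+\cE_0)$, which depends neither on $j$ nor on $\eta$. Put $b_{j+1}:=a_{j+1}+\tau(\Lambda)$. The hidden area at the restart is at most $\eta$, and the constant in Theorem \ref{thm:drift} does not depend on the genus. By that theorem and Lemma \ref{lem:boot}, almost every time in $(a_{j+1}+C(\Lambda)\eta,b_{j+1})$ is regular. We choose $\eta$ with $C(\Lambda)\eta\le2^{-j-4}\delta$, which completes the induction step.

We have $a_j\to\infty$. Use the $j$-th triple on $[a_j,a_{j+1})$. Both $\chi$ and $v$ match at the junctions, so the equations hold on $(0,\infty)$. Inequality \eqref{energy} follows from \eqref{energyW} and \eqref{drop}. Since $a_1>T^*$, the time $T^*$ and property (ii) are unchanged, and (iii) holds on each piece. By \eqref{drop}, the times which are not regular have measure at most
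\[
\sum_{j\ge0}\big(c_j-b_j+2^{-j-2}\delta\big)\le\frac{\cE_0}\lambda+\frac\delta2<\delta .
\]
They form a relatively closed set by definition. This proves (i) and Theorem \ref{thm:ns}. \qed

\end{document}
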